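\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\U}{\mathcal U}
\newcommand{\Hh}{\widehat H}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{Support of the spectrum of sparse non-Hermitian random matrices with bidirectional couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
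\maketitle

\begin{abstract}
We consider non-Hermitian random matrices carried by an Erd\H os--R\'enyi graph of fixed mean degree $d>1$. The two entries attached to an edge are nonzero. They have either always the same sign, as for competitive and mutualistic interactions, or always opposite signs, as for predator--prey interactions. The cavity method predicts that the bulk of the spectrum is the region where the trivial solution of the cavity equations is unstable. We prove this prediction.

The instability region is $\U=\{z:\min_{0\le p\le1}\kappa_p(z)>1\}$, where $\kappa_p$ is the growth rate of a fractional moment of the Green function on the Poisson Galton--Watson tree. Away from the line containing the eigenvalues of finite trees, the support of the Brown measure of the tree operator is exactly the closure of $\U$. When the couplings have a bounded density, we also prove that the empirical eigenvalue distribution converges to this measure. As an application, we find the threshold at which a sparse predator--prey system acquires a positive proportion of unstable modes.
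\end{abstract}

\section{Introduction}

If the pairs $(A_{uv},A_{vu})$ of a large dense matrix are independent and identically distributed, then its rescaled eigenvalues fill an ellipse \cite{NO}. This elliptic law underlies the standard stability criteria for large ecosystems \cite{AT}. When each row has only a bounded number of nonzero entries on average, the ellipse is replaced by a region that depends on the mean degree and on the whole law of the couplings. In this paper we determine that region.

In the physics literature the region is computed by the cavity method \cite{RP,MNR}. The Hermitized resolvent satisfies a recursion on the limiting tree. Without regularization, this recursion has a so-called trivial solution, and a point $z$ is assigned to the spectrum when the trivial solution is linearly unstable. Mambuca, Cammarota and Neri \cite{MCN} applied this rule to predator--prey, or \emph{antagonistic}, matrices on Erd\H os--R\'enyi graphs. Giammanco, Valigi and Cammarota \cite{GVC} added diagonal disorder. They note in \cite[Section~3.1]{GVC} that they know of no rigorous result on whether the rule identifies the bulk.

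The existing rigorous results concern matrices with one-way edges. Sah, Sahasrabudhe and Sawhney \cite{SSS} proved that matrices with independent Bernoulli$(d/n)$ entries have a limiting eigenvalue distribution. Coste and Zhu \cite{CZ} showed that its outer radius is $\sqrt d$, leaving open whether the support has gaps. Heiny and Louvaris \cite[Theorem~4.4]{HL} gave a fractional-moment formula for the outer radius of any rotationally invariant measure described by a suitable cavity recursion. Both results on the outer radius use two features of the one-way case. The trivial solution is the constant $1/z$, and rotational invariance expresses the mass outside a disk through the cavity variables.

Neither feature survives for bidirectional couplings. The trivial solution is the random Green function of a symmetric operator, and instability does not by itself produce eigenvalues. For instance, in the one-dimensional Hatano--Nelson model the nonreal eigenvalues lie only on the boundary of the unstable region \cite{GK}.

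We prove that on Erd\H os--R\'enyi graphs the eigenvalues fill the whole unstable region and, up to $o(n)$ of them, avoid the rest of the half-plane. Stability has to be measured by a minimum over fractional moments, as for random walks in a random environment on trees \cite{LP}; the first moment can give the wrong answer. The relevant exponents are analogues of the free energy function of Aizenman and Warzel \cite{AW}.

The main step is the absence of holes. We vary the asymmetry of the edges while keeping the products $A_{uv}A_{vu}$ fixed. On a tree the logarithmic potential is convex in this variation, like the Ronkin function of a polynomial \cite{PR}, and its derivative is a current through the edges. By Kiselman's minimum principle \cite{Kis}, the mean currents cannot depend on $z$ inside a hole. We then compare the currents through vertices carrying two different kinds of pendant paths, and find that they can be independent of $z$ only if the cavity variables collapse to the trivial solution. Collapse is impossible in the unstable region, by an adaptation of the Laplace transform argument in \cite[Proposition~4.2]{HL}.

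To pass to the eigenvalues of the finite matrices, we add edges while removing the regularization. The idea of controlling small singular values along a process that reveals the matrix, with the help of unique-neighbor expansion, is due to \cite{SSS}.

We do not treat mixtures of the two sign patterns, the part of the spectrum on the exceptional line, or sets of $o(n)$ outliers. For antagonistic matrices with a random diagonal, our results cover the half-plane to the right of all diagonal entries.

\subsection{Notation}

We write $\C_+=\{z:\im z>0\}$, $\log^+=\max(\log,0)$, and $\mu_M$ for the empirical eigenvalue distribution of a matrix $M$. In a rooted tree, $\partial v$ is the set of children of $v$, $T_v$ is the subtree of descendants of $v$ (including $v$), and $|v|$ is the generation of $v$. The size of generation $k$ is $Z_k$. The letters $c,C$ denote positive constants that may change from line to line.

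\section{The model and main results}

Fix $d>1$. Let $(\omega,r,r')$ be a random triple with $|\omega|=1$ and $r,r'\in(0,1]$, such that
\begin{equation}\label{eq:model}
(\omega,r,r')\stackrel d=(\overline\omega,r',r),\qquad \E|\log r|<\infty .
\end{equation}
Let $V$ be a bounded complex random variable with $\im V\le0$. Attach independent copies of the triple to the edges of the Erd\H os--R\'enyi graph $G(n,d/n)$, and independent copies $V_v$ of $V$ to its vertices. Define $A_n$ by
\[
(A_n)_{uv}=\omega r,\qquad (A_n)_{vu}=\overline\omega r'\quad\text{for each edge }\{u,v\},\ u<v,
\qquad (A_n)_{vv}=V_v,
\]
all other entries being zero. For adjacent $u,v$, put
\[
r_{uv}=|(A_n)_{uv}|,\qquad b_{uv}=r_{uv}r_{vu},\qquad h_{uv}=\tfrac12\log(r_{uv}/r_{vu}).
\]
Given $b_{uv}$, the asymmetry $h_{uv}$ has a symmetric law.

Sign-symmetric matrices correspond to $\omega=\pm1$ and real $V$. If $J_n$ is antagonistic, that is, $(J_n)_{uv}(J_n)_{vu}<0$ on every edge, and has a nonpositive diagonal, then $A_n=iJ_n$ is of the above form with $\omega=\pm i$. Up to scaling and a shift, this includes Model~A of \cite{MCN} and the interaction-like ensemble of \cite{GVC}.

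\subsection{The limiting measure and the stability exponent}

The local limit of the graph is the Poisson$(d)$ Galton--Watson tree $T$ with root $o$. On a tree the phases $\omega$ are removed by a diagonal unitary. We therefore define $A$ on $\ell^2(T)$ by $A_{uv}=r_{uv}$ and $A_{vv}=V_v$. With $Y=z-A$, let
\[
\Phi_t(z)=\tfrac12\E\langle e_o,\log(Y^*Y+t^2)e_o\rangle,\qquad
\Phi=\lim_{t\downarrow0}\Phi_t,\qquad \mu=\frac1{2\pi}\Delta\Phi .
\]
The function $\Phi$ is subharmonic, and the probability measure $\mu$ is the Brown measure of $A$ \cite{HS}. It is the spectral distribution computed by the cavity method.

Let $A^{\sym}$ have off-diagonal entries $\sqrt{b_{uv}}$ and the same diagonal, and let $\Phi^{\sym}$ be its potential. For $z\in\C_+$, the trivial solution is
\begin{equation}\label{eq:gamma}
\gamma_v=\langle e_v,(z-A^{\sym}|_{T_v})^{-1}e_v\rangle
=\Big(z-V_v-\sum_{u\in\partial v}b_{vu}\gamma_u\Big)^{-1}.
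\end{equation}
The linearized cavity equation of \cite{MCN,GVC} is $\delta_v=|\gamma_v|^2\sum_{u\in\partial v}r_{vu}^2\delta_u$. Its iterates give a vertex $x$, with ancestors $o=x_0,\dots,x_k=x$, the weight
\[
\Pi_x=\prod_{j=1}^k|\gamma_{x_{j-1}}|^2\,r_{x_{j-1}x_j}^2 .
\]
Define
\[
\kappa_p(z)=\lim_{k\to\infty}\Big(\E\sum_{|x|=k}\Pi_x^p\Big)^{1/k},\qquad
\Lambda(z)=\min_{0\le p\le1}\kappa_p(z),\qquad
\U=\{z\in\C_+:\Lambda(z)>1\}.
\]
Lemma~\ref{lem:exponent} shows that the limit exists and that $\U$ is open.

\begin{theorem}[Support of the limiting measure]\label{thm:support}
Assume \eqref{eq:model}. Then
\[
\supp\mu\cap\C_+=\overline{\U}\cap\C_+ .
\]
Moreover, $\Phi=\Phi^{\sym}$ on $\C_+\setminus\U$.
\end{theorem}

If $V$ is real, then $\mu$ is invariant under conjugation, so the theorem describes the entire nonreal support. In particular, $\mu$ is carried by $\R$ if and only if $\Lambda\le1$ on $\C_+$.

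\begin{remark}[Both phases occur, and fractional moments are needed]\label{rem:bounds}
Put $\eta=\im z$. Since $|\gamma_v|\le1/\eta$, equation \eqref{eq:gamma} gives
\[
\E\sum_{v\in\partial o}\Big(\frac{r_{ov}}{|z-V_o|+\eta^{-1}\sum_{u\in\partial o}b_{ou}}\Big)^{2p}
\le\kappa_p(z)\le d\,\eta^{-2p}\,\E r^{2p}.
\]
Take $V=0$, let $(r,r')$ equal $(1,\varepsilon)$ or $(\varepsilon,1)$ with equal probabilities, and fix $z=i\eta$ with $\eta^2<d/2$. For small $\varepsilon$, these bounds give $\Lambda(z)>1$ if $d>2$, and $\Lambda(z)<1<\kappa_1(z)$ if $d<2$.
\end{remark}

\subsection{Convergence of the eigenvalues}

For the finite matrices we assume in addition that
\begin{equation}\label{eq:density}
\text{given }\omega,\text{ the pair }(r,r')\text{ has a density bounded by a fixed constant.}
\end{equation}

\begin{theorem}[Eigenvalue limit]\label{thm:esd}
Assume \eqref{eq:model} and \eqref{eq:density}. For every $f\in C_c(\C_+)$,
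\[
\int f\,d\mu_{A_n}\longrightarrow\int f\,d\mu\qquad\text{in probability.}
\]
If $V$ is real, then $\mu_{A_n}\to\mu$ weakly on $\C$, in probability.
\end{theorem}

\begin{corollary}[Unstable modes of predator--prey systems]
Let $J_n$ be antagonistic with nonpositive diagonal, and suppose that $A_n=iJ_n$ satisfies \eqref{eq:model} and \eqref{eq:density}. Put $x_*=\sup\{\im z:z\in\U\}$, with $x_*=0$ if $\U$ is empty. Then $x_*\le(d\,\E r^2)^{1/2}$. The proportion of eigenvalues of $J_n$ with real part larger than $x$ tends to zero in probability if $x>x_*$. If $0<x<x_*$, it exceeds a positive constant with probability tending to one.
\end{corollary}

\begin{proof}
The bound on $x_*$ follows from Remark~\ref{rem:bounds}. Since $\im(i\lambda)=\re\lambda$, the other claims follow from the two theorems and the tightness estimate $\E\int|z|^2d\mu_{A_n}\le n^{-1}\E\operatorname{Tr}A_n^*A_n\le C$.
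\end{proof}

\section{The cavity recursion}\label{sec:cavity}

{\it Throughout this section $z\in\C_+$, $\eta=\im z$, $0<t\le1$ and $L=\log(1/t)$. Constants are locally uniform in $z\in\C_+$ and $d>1$.}

\subsection{The root block}

Put
\[
\mathcal B=\begin{pmatrix}t&-Y^*\\Y&t\end{pmatrix},\qquad
\mathcal G=\mathcal B^{-1}=
\begin{pmatrix}t(Y^*Y+t^2)^{-1}&Y^*(YY^*+t^2)^{-1}\\-Y(Y^*Y+t^2)^{-1}&t(YY^*+t^2)^{-1}\end{pmatrix}.
\]
We view these as arrays of $2\times2$ blocks indexed by vertices, and use the same notation for $Y_n=z-A_n$. Let
\[
\Psi_t=\tfrac12\log\det(Y_n^*Y_n+t^2)=\tfrac12\log\det\mathcal B .
\]

We use the following standard facts from \cite{BLS}, \cite[Section~2]{BCC} and \cite{AL}. On a Poisson tree with bounded weights, $i(\mathcal B-t)$ is essentially self-adjoint on finitely supported vectors. Consequently, the entries of $\mathcal G$ are limits of those for finite truncations of the tree, and also local limits of those for $G(n,d/n)$. In particular $\Psi_t/n\to\Phi_t(z)$ in $L^1$. Finally, the marked tree satisfies the mass transport principle $\E\sum_{v\sim o}f(o,v)=\E\sum_{v\sim o}f(v,o)$.

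Let
\[
G_v=\begin{pmatrix}H_v&g_v\\-\overline{g_v}&\Hh_v\end{pmatrix}
\]
be the block at $v$ of the inverse of $\mathcal B|_{T_v}$. Then $0<H_v,\Hh_v\le1/t$.

\begin{lemma}[Cavity equations]\label{lem:cavity}
Define
\[
w_v=z-V_v-\sum_{u\in\partial v}b_{vu}g_u,\qquad
Q_v=t+\sum_{u\in\partial v}r_{vu}^2H_u,\qquad
P_v=t+\sum_{u\in\partial v}r_{uv}^2\Hh_u,
\]
and put $N_v=|w_v|^2+P_vQ_v$ and $D_v=P_vQ_v/N_v$. Then
\begin{equation}\label{eq:cavity}
g_v=\frac{\overline{w_v}}{N_v}=\frac{1-D_v}{w_v},\qquad H_v=\frac{Q_v}{N_v},\qquad \Hh_v=\frac{P_v}{N_v},
\end{equation}
and
\begin{equation}\label{eq:bounds}
\im w_v\ge\eta,\qquad \im g_v\le0,\qquad |g_v|\le\eta^{-1},\qquad H_v\Hh_v\le\eta^{-2}.
\end{equation}
These statements hold for any bounded positive weights with the same products $b_{uv}$.
\end{lemma}

\begin{proof}
For $u\ne v$ adjacent, $\mathcal B_{vu}=\left(\begin{smallmatrix}0&r_{uv}\\-r_{vu}&0\end{smallmatrix}\right)$. The Schur complement formula gives
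\[
G_v^{-1}=\mathcal B_{vv}-\sum_{u\in\partial v}\mathcal B_{vu}G_u\mathcal B_{uv}
=\begin{pmatrix}P_v&-\overline{w_v}\\w_v&Q_v\end{pmatrix},
\]
which is \eqref{eq:cavity}. The first two bounds in \eqref{eq:bounds} follow by induction on finite trees, and then by truncation. The other two follow from $|w_v|\ge\eta$.
\end{proof}

Exchanging $r_{uv}$ and $r_{vu}$ on all edges shows that $H_o\stackrel d=\Hh_o$. Since $D_o\le P_oQ_o/\eta^2$, it follows that, along any sequence $t\to0$,
\begin{equation}\label{eq:HtoD}
H_o\to0\ \text{in probability}\quad\Longrightarrow\quad D_o\to0\ \text{in probability}.
\end{equation}

\subsection{Deforming the asymmetry}

Give every edge an additional independent label, uniform on $\{0,1,2\}$. Let $\phi_{uv}=-\phi_{vu}$ be a real measurable function of the marked neighborhood of the edge $(u,v)$, of some fixed radius. Define $A^\zeta$ by multiplying $A_{uv}$ by $e^{\zeta\phi_{uv}}$ for $u\neq v$. This leaves the products $b_{uv}$ unchanged. We use two cases: $\phi$ bounded and $\zeta\in\C$, or $\phi=-h$ and $\zeta\in[0,1]$. In the second case $A^1=A^{\sym}$. Write $F_t(z,\zeta)$ and $F(z,\zeta)$ for the potentials $\Phi_t$ and $\Phi$ of $A^\zeta$.

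\begin{lemma}[Currents]\label{lem:current}
For real $s$,
\begin{equation}\label{eq:current}
\partial_sF_t(z,s)=\frac12\E\sum_{v\in\partial o}\phi_{ov}\,j_{ov},\qquad
j_{ov}=\frac{r_{ov}^2H_vP_o-r_{vo}^2\Hh_vQ_o}{N_o},
\end{equation}
where $j$ is computed for $A^s$. It is an antisymmetric function on the edges, and $|j_{ov}|\le D_o$. If $\phi$ is bounded, then $F_t$ and $F$ are plurisubharmonic in $(z,\zeta)$ and do not depend on $\im\zeta$. In particular, they are convex in $s$.
\end{lemma}

\begin{proof}
On a finite graph, the derivative of $\Psi_t$ with respect to the single variable $h_{uv}=-h_{vu}$ is
\[
j_{uv}=\tfrac12\operatorname{tr}\big(\dot{\mathcal B}_{uv}\mathcal G_{vu}+\dot{\mathcal B}_{vu}\mathcal G_{uv}\big).
\]
This is antisymmetric and bounded by $C/t$. Integrating in $s$ and taking the local limit gives the first formula in \eqref{eq:current}. On the tree, $\mathcal G_{vo}=-G_v\mathcal B_{vo}G_o$ and $\mathcal G_{ov}=-G_o\mathcal B_{ov}G_v$. Hence $j_{ov}$ is the derivative of $\frac12\log\det G_o^{-1}=\frac12\log N_o$ with $G_v$ held fixed. This gives the second formula, and the bound $|j_{ov}|\le D_o$.

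By the Cauchy--Binet formula, $e^{\Psi_t}$ is the Euclidean norm of the vector of maximal minors of $\binom{Y_n}{tI}$. This vector is holomorphic in $(z,\zeta)$, so $\Psi_t$ is plurisubharmonic. The property passes to the locally uniform limit $F_t$ of $\E\Psi_t/n$, and to the decreasing limit $F$. On the tree, a change of $\im\zeta$ is a conjugation by a diagonal unitary.
\end{proof}

All singular values of $z-A_n^{\sym}$ are at least $\eta$. Thus $\Phi^{\sym}$ is the locally bounded limit of the harmonic functions $n^{-1}\E\log|\det(z-A_n^{\sym})|$. It is therefore harmonic on $\C_+$, and $\Phi^{\sym}\ge\log\eta$. By \eqref{eq:current}, $\Phi\ge\Phi^{\sym}-\frac d2\E|h|$, and all the potentials $F(z,s)$ are finite.

The quantity $t\partial_tF_t=\E[tH_o]=\E[t\Hh_o]$ is nondecreasing in $t$. So, for each of the operators $A^s$,
\begin{equation}\label{eq:kernel}
L\,\E[tH_o]=L\,\E[t\Hh_o]\le F_1(z,s)-F(z,s)\le C .
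\end{equation}

\subsection{The stability exponent}

Let $K=(1+\eta^{-2})^2$ and $M_k(p)=\E\sum_{|x|=k}\Pi_x^p$. For $x\ne o$, define $\Pi_x'$ like $\Pi_x$, but with the Green functions $\gamma$ computed in $T\setminus T_x$. Then $\Pi'_x$ is independent of $T_x$.

\begin{lemma}[Properties of the exponent]\label{lem:exponent}
\begin{enumerate}
\item[\textup{(i)}] We have $K^{-1}\Pi'_x\le\Pi_x\le K\Pi'_x$. For $p\in[0,1]$ the limit $\kappa_p$ exists and satisfies $K^{-2}\kappa_p^k\le M_k(p)\le K^2\kappa_p^k$. It is continuous in $(p,z)$, and $\kappa_0=d$.
\item[\textup{(ii)}] For $A^{\sym}$, one has $\kappa_1^{\sym}<1$.
\item[\textup{(iii)}] If $\Lambda(z)>1$, then $\sup_k\E\sum_{|x|=k}\min(1,\Pi_x)=\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $y$ be the parent of $x$. Let $R$ and $R'$ be the resolvents of $A^{\sym}$ on $T$ and on $T\setminus T_x$. The product formula for Green functions on a tree gives $\Pi_x/\Pi'_x=|R_{oy}/R'_{oy}|^2$. Eliminating $T_x$ adds $b_{yx}\gamma_x$ to the potential at $y$, so
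\[
R_{oy}=R'_{oy}(1+b_{yx}\gamma_xR_{yy}),\qquad R'_{oy}=R_{oy}(1-b_{yx}\gamma_xR'_{yy}).
\]
Both brackets have modulus at most $1+\eta^{-2}$, which proves the first claim. Splitting a path at generation $k$ now gives $K^{-2}M_kM_l\le M_{k+l}\le K^2M_kM_l$. Fekete's lemma gives the limit and the two-sided bound. Continuity follows because each $M_k$ is continuous.

(ii) We have $\sum_x\Pi_x^{\sym}|\gamma_x|^2=\|Re_o\|^2\le\eta^{-2}$. By (i), generation $k$ contributes at least $K^{-4}(\kappa_1^{\sym})^k\,\E|\gamma_o|^2$ to the expectation of this sum. Hence $\kappa_1^{\sym}<1$.

(iii) Choose $\ell$ with $K^{-4}\Lambda^\ell>1$. Define the law of a bounded positive variable $\xi$ by
\[
d^\ell\,\E f(\xi)=\E\sum_{|x|=\ell}f(\Pi'_x/K).
\]
By (i), $\min_{0\le p\le1}d^\ell\E\xi^p>1$. Cut a path of length $m\ell$ into $m$ blocks and apply (i) to each block. With independent copies $\xi_i$, this gives
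\[
\E\sum_{|x|=m\ell}\min(1,\Pi_x)\ge d^{m\ell}\,\E\min(1,\xi_1\cdots\xi_m).
\]
We conclude by Chernoff's tilting argument. Let $p_*$ minimize $\E\xi^p$ on $[0,1]$, and tilt the law of $\xi$ by $\xi^{p_*}$. The tilted mean of $\log\xi$ is zero if $0<p_*<1$, nonnegative if $p_*=0$, and nonpositive if $p_*=1$. In each case the law of large numbers gives $\E\min(1,\xi_1\cdots\xi_m)\ge(\E\xi^{p_*})^me^{-o(m)}$.
\end{proof}

\subsection{Tightness of the cavity variables}

The next estimate concerns the undeformed operator. It expresses conservation of the current.

\begin{proposition}[Tail bound]\label{prop:tight}
Uniformly in $t\in(0,1]$ and $M\ge2$,
\[
\Pp(H_o\ge M)\le C(\log M)^{-1/3}.
\]
In particular, $\E\log^+H_o\le CL^{2/3}$.
\end{proposition}

\begin{proof}
For adjacent $u,v$, a subscript $v|u$ denotes the cavity quantity at $v$ after the edge $\{u,v\}$ has been deleted. The determinant
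\[
\Delta_{uv}=\det(I-G_{u|v}\mathcal B_{uv}G_{v|u}\mathcal B_{vu})
\]
is symmetric in $u,v$, and $N_o=N_{o|v}\Delta_{ov}$. Put $x_{uv}=r_{uv}^2\Hh_{u|v}H_{v|u}/\Delta_{uv}$. For distinct $u,v\in\partial o$, put $y_{uv}=r_{uo}^2\Hh_u\,r_{ov}^2H_v/N_o$. Then
\[
x_{ov}=\frac{r_{ov}^2H_vP_{o|v}}{N_o}\ge\sum_{u\ne v}y_{uv},\qquad
x_{uo}=\frac{r_{uo}^2\Hh_uQ_{o|u}}{N_o}=\sum_{v\ne u}y_{uv}+\frac{t\,r_{uo}^2\Hh_u}{N_o}.
\]
By mass transport, $\E\sum_vx_{ov}\log^+H_v=\E\sum_ux_{uo}\log^+H_{o|u}$. Since $\log^+H_{o|u}\le L$, this and \eqref{eq:kernel} imply
\begin{equation}\label{eq:balance}
\E\sum_{u\ne v}y_{uv}\big(\log^+H_v-\log^+H_{o|u}\big)\le L\,\E[t\Hh_o]\le C .
\end{equation}

We first bound the negative terms. Write $y_{uv}=x_{uo}\pi_{uv}$, where $\pi_{uv}=r_{ov}^2H_v/Q_{o|u}\le1$. We have $H_{o|u}\le Q_{o|u}/\eta^2\le H_v/(\eta^2\pi_{uv})$. Each term of \eqref{eq:balance} is therefore at least
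\[
-x_{uo}\pi_{uv}\log^+\frac1{\eta^2\pi_{uv}}\ge-Cx_{uo}.
\]
As $\sum_ux_{uo}\le1$, the negative terms sum to at least $-C|\partial o|$.

Now fix $\varepsilon>0$ with $\Pp(r,r'\ge\varepsilon)>0$. Consider the event that $o$ has exactly three children $u,u',v$, that the six incident weights are at least $\varepsilon$, and that $\Hh_u\ge\Hh_{u'}\ge M$ and $H_v\ge M$. Its probability is at least $c\,\Pp(H_o\ge M)^3$. On this event, for large $M$, \eqref{eq:bounds} gives $H_u,H_{u'},\Hh_v\le1$. Hence $N_o\le C\Hh_uH_v$ and $y_{uv}\ge c$. Also $H_{o|u}\le1/P_{o|u}\le1/(\varepsilon^2M)\le1$. Thus \eqref{eq:balance} yields $\Pp(H_o\ge M)^3\log M\le C$.

The last assertion follows by integrating the tail up to $M=1/t$.
\end{proof}

\section{Proof of Theorem~\ref{thm:support}}

We first identify the potential in the stable region. We then show that $D_o$ cannot tend to zero in the unstable region, whereas it must do so in a disk without mass.

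\subsection{The stable region}

\begin{proposition}[The potential outside $\U$]\label{prop:stable}
If $\Lambda(z)\le1$, then $\Phi(z)=\Phi^{\sym}(z)$.
\end{proposition}

\begin{proof}
Suppose first that $\kappa_p<1$ for some $p\in(0,1]$. Then $\sum_x\Pi_x^p$ has finite expectation, so $\sum_x\Pi_x<\infty$ almost surely. Hence the vector
\[
\psi(x)=\gamma_x\prod_{j=1}^{|x|}\gamma_{x_{j-1}}r_{x_{j-1}x_j}
\]
is square summable. By \eqref{eq:gamma}, $\sum_x\psi(x)(Yf)(x)=f(o)$ for every finitely supported $f$. Taking the supremum over such $f$, we get
\[
H_o=t\,\sup_f\big(2\re f(o)-\|Yf\|^2-t^2\|f\|^2\big)\le t\|\psi\|^2 .
\]
By \eqref{eq:HtoD}, $D_o\to0$ in probability as $t\to0$.

Now assume only $\Lambda(z)\le1$. Since $\kappa_0>1$, there is $p\in(0,1]$ with $\kappa_p\le1$. Take $\phi=-h$. For $0<s\le1$, the operator $A^s$ again belongs to our model, and its path weights are $\Pi_x^{1-s}(\Pi_x^{\sym})^s$. Define $q\in(0,1]$ by $1/q=(1-s)/p+s$. By H\"older's inequality and Lemma~\ref{lem:exponent}(ii), the exponent of $A^s$ at $q$ is at most
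\[
\kappa_p^{q(1-s)/p}(\kappa_1^{\sym})^{qs}<1 .
\]
So the first paragraph applies to every $A^s$ with $0<s\le1$. By Lemma~\ref{lem:current} and dominated convergence,
\[
|\Phi_t(z)-\Phi_t^{\sym}(z)|\le\frac12\int_0^1\E\Big[D_o^{(s)}\sum_{v\in\partial o}|h_{ov}|\Big]ds\longrightarrow0 ,
\]
where $D_o^{(s)}$ is computed for $A^s$.
\end{proof}

\subsection{No collapse in the unstable region}

\begin{proposition}[Instability]\label{prop:unstable}
If $\Lambda(z)>1$, then $\liminf_{t\downarrow0}\E D_o>0$.
\end{proposition}

\begin{proof}
Suppose that $\E D_o\to0$ along a sequence $t\to0$.

We claim that $g_o\to\gamma_o$ in probability. Iterate \eqref{eq:gamma} $k$ times, starting from arbitrary constants in the closed lower half-plane at generation $k$. The result is analytic in $z\in\C_+$ and bounded by $1/\im z$. For $\im z\ge2\sqrt d$, it differs from $\gamma_o$ by at most $Z_{k-1}(4d)^{1-k}$, which tends to zero almost surely. By Vitali's theorem, the iterates converge to $\gamma_o$ at every $z\in\C_+$, uniformly in the initial values. On the other hand, $|g_v-1/w_v|\le D_v/\eta$. So for fixed $k$, the difference between $g_o$ and the $k$-th iterate started from $(g_x)_{|x|=k}$ tends to zero in probability. The claim follows.

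Put $W_x=\min(1,\Pi'_x/(2K))$. By Lemma~\ref{lem:exponent}, we can fix $k$ with $\E\sum_{|x|=k}W_x\ge2$. Since $1/N_v\ge|g_v|^2$, equation \eqref{eq:cavity} gives
\[
H_v\ge|g_v|^2\sum_{u\in\partial v}r_{vu}^2H_u .
\]
Iterate this $k$ times, and use the claim together with $\Pi_x\ge2W_x$. With probability tending to one,
\begin{equation}\label{eq:super}
H_o\ge\sum_{|x|=k}W_xH_x .
\end{equation}

Fix $a\in(0,1)$. As in \cite[Proposition~4.2]{HL}, we normalize through the Laplace transform: choose $\lambda=\lambda_t$ with $\E(1-e^{-\lambda H_o})=a$. Put $y_x=1-e^{-\lambda H_x}$. By concavity, $1-e^{-\lambda W_xH_x}\ge W_xy_x$. On the event \eqref{eq:super}, Bonferroni's inequality therefore gives
\[
1-e^{-\lambda H_o}\ge1-\prod_{|x|=k}(1-W_xy_x)\ge\sum_xW_xy_x-\sum_{x\ne x'}y_xy_{x'} .
\]
Given the first $k$ generations, the $y_x$ are independent with mean $a$, and each $y_x$ is independent of $W_x$. Taking expectations and letting $t\to0$, we obtain $a\ge2a-a^2\E Z_k^2$. This is false for small $a$.
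\end{proof}

\subsection{Absence of holes}

{\it In this subsection $\Omega$ is an open disk with closure in $\C_+$ and $\mu(\Omega)=0$. We assume $\Pp(h\ne0)>0$.}

We use the following form of Kiselman's minimum principle \cite{Kis}. If a function is plurisubharmonic on $\Omega\times\{0<\re\zeta<1\}$ and does not depend on $\im\zeta$, then its infimum over $\zeta$ is subharmonic on $\Omega$ or identically $-\infty$.

\begin{lemma}[Rigidity of mean currents]\label{lem:rigid}
For every bounded $\phi$, the right derivative $\partial_s^+F(z,0)$ does not depend on $z\in\Omega$.
\end{lemma}

\begin{proof}
The function $F(\cdot,0)=\Phi$ is harmonic on $\Omega$. Fix $z_1\in\Omega$ and put $a=\partial_s^+F(z_1,0)$. By the minimum principle,
\[
z\longmapsto\inf_{0<s<1}\big(F(z,s)-as\big)-F(z,0)
\]
is subharmonic. It is nonpositive, and by convexity it vanishes at $z_1$. Hence it vanishes identically. This means that $\partial_s^+F(z,0)\ge a$ for all $z\in\Omega$. Since $z_1$ was arbitrary, the lemma follows.
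\end{proof}

We now construct the deformations to which the lemma will be applied. Fix $b_0>0$ in the support of the law of $b_{uv}$, and $V_0$ in that of $V$. Put
\[
\beta_1(z)=\frac{b_0}{z-V_0},\qquad \beta_2(z)=\frac{b_0}{z-V_0-\beta_1(z)} .
\]
These functions do not vanish on $\C_+$, and $\beta_1/\beta_2=1-b_0(z-V_0)^{-2}$ is not constant.

For $i\in\{1,2\}$ and $m\ge1$, say that a vertex has \emph{type} $(i,m)$ if:
\begin{itemize}
\item it has exactly one incident edge of label $1$, one of label $2$, and $m$ of label $0$;
\item each of its edges of label $0$ leads to a pendant path with exactly $i$ vertices;
\item the products and potentials on these paths, first edges included, lie within $1/m$ of $b_0$ and $V_0$.
\end{itemize}
Each type has positive probability. Given a finite linear combination $f$ of indicators of types, define
\[
\phi_{vu}=\sgn(h_{vu})\,\big(f(v)+f(u)\big)\,\mathbf1_{\{\{u,v\}\text{ has label }1\}} .
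\]
When the root has a type, let $u$ and $u'$ be its neighbors along the edges of labels $1$ and $2$. By Lemma~\ref{lem:current} and mass transport,
\begin{equation}\label{eq:typed}
\partial_sF_t(z,s)=\E\big[f(o)\sgn(h_{ou})\,j_{ou}\big].
\end{equation}

\begin{lemma}[The current through a typed vertex]\label{lem:typed}
For $z\in\Omega$, $s\in[0,1]$ and $t\in(0,1]$, there is a function $I_{z,s,t}:(0,\infty)\to[0,1]$ such that
\begin{equation}\label{eq:harnack}
I_{z,s,t}(y)\le\max(y/y',y'/y)^4\,I_{z,s,t}(y'),
\end{equation}
and, for every type $(i,m)$ with $m$ large, as $t\to0$,
\[
\E\big[\sgn(h_{ou})j_{ou}\bigm|o\text{ has type }(i,m)\big]
=\big(1+O(1/m)\big)\,I_{z,s,t}(m|\beta_i(z)|)+O(\|f\|_\infty s)+o(1).
\]
The constants in the $O$-terms depend only on $\Omega$ and the model. The function $I_{z,0,t}$ does not depend on $f$.
\end{lemma}

\begin{proof}
Condition on the type of $o$. Vertices with a type have degree at least three. Hence the pendant paths and the edge $\{o,u'\}$ are not deformed, and no pendant path attached to a vertex of $T_u\cup T_{u'}$ contains $o$. It follows that the deformed subtrees $T_u$ and $T_{u'}$ are independent of each other, of the pendant paths at $o$, and of the original weights on $\{o,u\}$ and $\{o,u'\}$. Their laws do not depend on the type of $o$.

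The source $t$ and the pendant paths contribute at most $Cmt$ to $P_o$ and $Q_o$. Dropping these contributions from \eqref{eq:current} changes $j_{ou}$ by at most $Cmt(H_o+\Hh_o)$. By \eqref{eq:kernel}, the expectation of this error is $o(1)$. What remains is $\mathsf j(\widetilde h,Z)$, where $\widetilde h$ is the deformed value of $h_{ou}$ and
\begin{gather*}
\mathsf j(\theta,Z)=\frac{e^{2\theta}X_1-e^{-2\theta}X_2}{Z+e^{2\theta}X_1+e^{-2\theta}X_2},\qquad
X_1=b_{ou}r_{u'o}^2H_u\Hh_{u'},\qquad X_2=b_{ou}r_{ou'}^2\Hh_uH_{u'},\\
Z=|w_o|^2+b_{ou}^2H_u\Hh_u+b_{ou'}^2H_{u'}\Hh_{u'} .
\end{gather*}
Each pendant path contributes $\beta_i+O(1/m)+O(t^2)$ to $\sum_{v\in\partial o} b_{ov}g_v$. For small $t$, \eqref{eq:bounds} therefore gives
\begin{equation}\label{eq:Z}
Z=m^2|\beta_i(z)|^2\big(1+O(1/m)\big).
\end{equation}

With $Y_1=e^{2\theta}X_1$ and $Y_2=e^{-2\theta}X_2$, we compute
\[
\partial_\theta\mathsf j=2\,\frac{Z(Y_1+Y_2)+4Y_1Y_2}{(Z+Y_1+Y_2)^2}\in(0,2],\qquad
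\Big|\frac{\partial\log\partial_\theta\mathsf j}{\partial\log Z}\Big|\le2 .
\]
So replacing $\widetilde h$ by $h_{ou}$ costs at most $4\|f\|_\infty s$. The variables $Z,X_1,X_2$ do not depend on the sign of $h_{ou}$. Averaging $\sgn(h_{ou})\mathsf j(h_{ou},Z)$ over this sign gives
\begin{equation}\label{eq:J}
J(Z)=\frac12\int_{-|h_{ou}|}^{|h_{ou}|}\partial_\theta\mathsf j(\theta,Z)\,d\theta\in[0,1].
\end{equation}
Moreover, $J(Z)\le\max(Z/Z',Z'/Z)^2J(Z')$. Define $I_{z,s,t}(y)=\E J(y^2)$. This involves only the law of $(h_{ou},X_1,X_2)$, which is the same for all types. The lemma now follows from \eqref{eq:Z}.
\end{proof}

\begin{proposition}[Collapse in a hole]\label{prop:hole}
For every $z_1\in\Omega$, one has $D_o\to0$ in probability along some sequence $t\to0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:tight}, we can choose a sequence $t\to0$ along which $H_o$ and $\Hh_o$ at $z_1$ converge jointly in law, with finite limits. Then $I_{z_1,0,t}$ converges pointwise to a function $I$. It is given by the same formula as in the proof of Lemma~\ref{lem:typed}, with the limiting variables $X_1,X_2$. This function satisfies \eqref{eq:harnack}, and $I(y)\to0$ as $y\to\infty$ by dominated convergence.

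The function $|\beta_1/\beta_2|$ is not constant on $\Omega$. We can therefore choose $z_2\in\Omega$ and $\{i,i'\}=\{1,2\}$ such that
\[
\varrho:=\Big|\frac{\beta_i(z_2)\,\beta_{i'}(z_1)}{\beta_{i'}(z_2)\,\beta_i(z_1)}\Big|>1 .
\]
For large $m$, put $m'=\lceil m|\beta_i(z_2)/\beta_{i'}(z_2)|\rceil$. Consider the types $\tau=(i,m)$ and $\tau'=(i',m')$, and let
\[
f=\frac{\mathbf1_\tau}{\Pp(\tau)}-\Big(1+\frac{C_1}m\Big)\frac{\mathbf1_{\tau'}}{\Pp(\tau')} .
\]

At $z_2$, the numbers $m|\beta_i|$ and $m'|\beta_{i'}|$ agree up to a factor $1+O(1/m)$. If the constant $C_1$ is large enough, independently of $m$, then \eqref{eq:typed} and Lemma~\ref{lem:typed} give
\[
\limsup_{t\to0}\partial_sF_t(z_2,s)\le C_ms,\qquad 0\le s\le1 .
\]
The derivatives are bounded uniformly in $t$, so integration gives $F(z_2,s)-F(z_2,0)\le C_ms^2$. By Lemma~\ref{lem:rigid}, $\partial_s^+F(z_1,0)\le0$. Since $F_t$ is convex in $s$ and converges pointwise to $F$, we deduce that
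\[
\limsup_{t\to0}\partial_sF_t(z_1,0)\le0 .
\]
Now apply \eqref{eq:typed} and Lemma~\ref{lem:typed} at $z_1$, with $s=0$. We obtain
\[
I(m|\beta_i(z_1)|)\le(1+C/m)\,I(m'|\beta_{i'}(z_1)|).
\]
The ratio of the two arguments is $\varrho(1+O(1/m))$. By \eqref{eq:harnack}, it follows that
\[
I(y)\le(1+C/y)\,I(\varrho y)\qquad\text{for all large }y .
\]
The product $\prod_{k\ge0}(1+C\varrho^{-k}/y)$ converges, and $I(\varrho^ky)\to0$. Hence $I(y)=0$ for large $y$.

By \eqref{eq:J}, the limiting variable $X_1$ vanishes almost surely on $\{h_{ou}\ne0\}$. The edge weights are positive and independent of $(H_u,\Hh_{u'})$, so $H_u\Hh_{u'}\to0$ in probability. The two factors are independent and both have the law of $H_o$. Thus $H_o\to0$ in probability, and \eqref{eq:HtoD} finishes the proof.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:support}]
Proposition~\ref{prop:stable} gives $\Phi=\Phi^{\sym}$ on $\C_+\setminus\U$. Since $\Phi^{\sym}$ is harmonic, $\mu$ vanishes on $\C_+\setminus\overline\U$.

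If $h=0$ almost surely, then $\U$ is empty by Lemma~\ref{lem:exponent}(ii), and we are done. Otherwise, Propositions~\ref{prop:unstable} and~\ref{prop:hole} show that no point of $\U$ has a neighborhood of zero mass. Hence $\overline\U\subset\supp\mu$.
\end{proof}

\section{Proof of Theorem~\ref{thm:esd}}

{\it Throughout this section we assume \eqref{eq:density} and fix $z\in\C_+$. The graph is $G(n,d'/n)$, with edge set $E_n$, and all estimates are uniform in $d'\in[(1+d)/2,d]$. We put $t=e^{-L}$. Except where the tree is mentioned, $H_v$ and $\Hh_v$ now denote the diagonal entries of the block $\mathcal G_{vv}$ of the finite matrix.}

We must show that $\Psi_0=\log|\det Y_n|$ is close to $\Psi_t$ for small fixed $t$. Increasing $L$ lowers $\Psi_t$ at the rate
\[
\mathcal N_t:=t\partial_t\Psi_t=t\sum_vH_v=t\sum_v\Hh_v .
\]
We show that, whenever $\mathcal N_t$ is not very small, this loss can be compensated by a slight increase of $d'$.

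\subsection{Anti-concentration}

\begin{lemma}[Multi-affine polynomials]\label{lem:anti}
Let $\mathsf p$ be a vector-valued polynomial in the weights $(r,r')$ of $m$ edges, affine in each variable. Let $\|\mathsf p\|_*$ be the largest norm of one of its coefficients. Then, conditionally on the phases,
\[
\E\|\mathsf p\|^{-1/2}\le C^m\|\mathsf p\|_*^{-1/2},\qquad \E\log\|\mathsf p\|\ge\log\|\mathsf p\|_*-Cm .
\]
\end{lemma}

\begin{proof}
By projecting on the largest coefficient, we may assume that $\mathsf p$ is scalar. Bound the density by a constant. Then integrate one variable at a time, using $\int_0^1|\alpha+\beta r|^{-1/2}dr\le C\max(|\alpha|,|\beta|)^{-1/2}$. The second bound follows by Jensen's inequality.
\end{proof}

The constant coefficient of $\det Y_n$ is $\prod_v(z-V_v)$, of modulus at least $\eta^n$. Also $\Psi_1\le\frac12\operatorname{Tr}Y_n^*Y_n\le Cn+|E_n|$. Applying the lemma conditionally on the graph and the diagonal, we find that $W:=\Psi_1-\Psi_0$ satisfies
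\begin{equation}\label{eq:W}
\E e^{W/2}\le e^{Cn}.
\end{equation}
Since $\mathcal N_t$ is nondecreasing in $t$, we have $\mathcal N_t\le W/L$.

\begin{lemma}[Adding an edge]\label{lem:edge}
Let $u\neq v$ be nonadjacent, and add the edge $\{u,v\}$ with independent weights. The conditional expectation of the increment of $\Psi_t$ is at least $\frac12\log^+(H_v\Hh_u)-C$. The increment is at most
\[
C+C\sum_{x,y\in\{u,v\}}\log(1+\|\mathcal G_{xy}\|).
\]
\end{lemma}

\begin{proof}
Recall that $e^{\Psi_t}$ is the norm of the vector of maximal minors of $\binom{Y_n}{tI}$. This vector is affine in each of the two new weights. Adding $a$ to the single entry $(u,v)$ of $Y_n$ is a rank-two perturbation of $\mathcal B$, and it multiplies $\det\mathcal B$ by
\[
\big|1+a\,[Y_n^*(Y_nY_n^*+t^2)^{-1}]_{vu}\big|^2+|a|^2H_v\Hh_u .
\]
So the norm of one linear coefficient is at least $(H_v\Hh_u)^{1/2}$ times that of the constant coefficient. Lemma~\ref{lem:anti} gives the lower bound. For the upper bound, note that the full edge multiplies $\det\mathcal B$ by a $4\times4$ determinant with entries bounded by $1+C\max_{x,y\in\{u,v\}}\|\mathcal G_{xy}\|$.
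\end{proof}

\subsection{Spreading of approximate null vectors}

A \emph{unique neighbor} of a vertex set $S$ is a vertex outside $S$ with exactly one neighbor in $S$.

\begin{lemma}[Expansion]\label{lem:expand}
There is $\delta>0$ such that, with probability $1-O(n^{-3})$, no set $S$ of size $1\le m\le\delta n$ has both at most $\delta m/\log(n/m)$ connected components and at most $\delta m$ unique neighbors.
\end{lemma}

\begin{proof}
Let $\epsilon(\delta)$ denote quantities that tend to zero with $\delta$. There are at most $\binom mq m^{m-q}$ forests with $q$ trees on $m$ labelled vertices. For $q\le\delta m/\log(n/m)$, the expected number of $m$-sets with $q$ components is therefore at most
\[
\binom nm\binom mq\Big(\frac{d'm}n\Big)^{m-q}\le(ed')^m\Big(\frac{en}q\Big)^q\le(ed')^me^{\epsilon(\delta)m}.
\]
The number of unique neighbors of $S$ is independent of the edges inside $S$. It is binomial, with mean at least $(d'-\epsilon(\delta))m$. By Markov's inequality applied to $\delta$ raised to this number, it is at most $\delta m$ with probability at most $e^{-(d'-\epsilon(\delta))m}$.

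Since $d'e^{1-d'}<1$, the expected number of offending $m$-sets is at most $me^{-cm}$, with $c$ independent of small $\delta$. Finally, $q\ge1$ forces $m\ge\min(\sqrt n,(2\delta)^{-1}\log n)$. Summing over $m$ proves the lemma for small $\delta$.
\end{proof}

\begin{proposition}[Spreading]\label{prop:spread}
For all large $L$, the following holds outside an event of probability $O(n^{-3}+L^{-2})$. If $\mathcal N_t\ge n/L^2$, then at least $\delta n$ vertices satisfy $H_v\ge e^{L/4}$, and at least $\delta n$ vertices satisfy $\Hh_v\ge e^{L/4}$.
\end{proposition}

\begin{proof}
Put $R=L^{1/10}$. Call a vertex $v$ \emph{bad} if one of the following holds:
\begin{enumerate}
\item[(a)] $v$ or one of its neighbors has degree larger than $R$;
\item[(b)] a weight on an edge incident to $v$ is smaller than $e^{-R}$;
\item[(c)] $v$ lies in a connected set $\mathcal C$ with $|\mathcal C|\le R$, such that the principal submatrix $Y_{\mathcal C}$ has a singular value smaller than $e^{-R^3}$.
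\end{enumerate}
The events (a) and (b) have probability $O(e^{-R})$. In (c), we have $|\det Y_{\mathcal C}|\le e^{-R^3}(C+R)^R$. By Lemma~\ref{lem:anti}, this has conditional probability at most $e^{CR^2-R^3/2}$ given the graph. The expected number of connected $m$-sets containing $v$ is at most $(ed)^m$. So $v$ is bad with probability $O(e^{-R})$. We may therefore assume that there are at most $n/L^3$ bad vertices, and that the conclusion of Lemma~\ref{lem:expand} holds.

Let $\psi_v\in\C^n$ be row $v$ of $\sqrt t\,(Y_n^*Y_n+t^2)^{-1/2}$. Then
\begin{equation}\label{eq:null}
\|\psi_v\|^2=H_v,\qquad \Big\|\sum_x(Y_n)_{vx}\psi_x\Big\|^2\le t\le1 .
\end{equation}
For $0\le j\le\sqrt L$, put $\lambda_j=e^{L/4-2jR^3}$ and $S_j=\{v:\|\psi_v\|\ge\lambda_j\}$. Note that $\lambda_j\ge e^{L/8}$. Since $\sum_vH_v\ge ne^L/L^2$ and $H_v\le e^L$, we have $|S_0|\ge n/(2L^2)$. As $(1+R^{-3})^{\lfloor\sqrt L\rfloor}>2L^2$, there is $j\le\sqrt L-1$ with
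\[
|S_{j+1}|\le(1+R^{-3})|S_j| .
\]
Put $S=S_j$. Call a vertex \emph{exceptional} if it is bad, lies in $S_{j+1}\setminus S$, or has a neighbor there. The number of exceptional vertices is at most
\[
n/L^3+(R+1)R^{-3}|S|\le|S|/R .
\]

Every unique neighbor of $S$ is exceptional. Otherwise \eqref{eq:null} at that vertex would give $e^{-R}\lambda_j\le1+(C+R)\lambda_{j+1}$, which is false.

Every component $\mathcal C$ of $S$ with $|\mathcal C|\le R$ contains an exceptional vertex. Otherwise \eqref{eq:null} at the vertices of $\mathcal C$ would give $e^{-R^3}\lambda_j\le\sqrt R\,(1+R\lambda_{j+1})$, which is also false.

Thus $S$ has at most $|S|/R$ unique neighbors and at most $2|S|/R$ components. Since $\log(n/|S|)\le\log(2L^2)$, Lemma~\ref{lem:expand} forces $|S|>\delta n$ for large $L$. On $S$ we have $H_v\ge e^{L/4}$. The same argument for $Y_n^*$ gives the claim for $\Hh$.
\end{proof}

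\subsection{Removing the regularization}

\begin{proposition}[Convergence of the log-determinant]\label{prop:logdet}
For $d'=d$, one has $\Psi_0/n\to\Phi(z)$ in $L^1$.
\end{proposition}

\begin{proof}
Put $U_n(d',L)=n^{-1}\E\Psi_{e^{-L}}$. Differentiating in the edge probability gives
\begin{equation}\label{eq:russo}
\partial_{d'}U_n=\frac1{n(n-d')}\,\E\sum_{\{u,v\}\notin E_n}\big(\text{increment of }\Psi_t\text{ on adding }\{u,v\}\big).
\end{equation}
Let $\mathcal E$ be the event that $\mathcal N_t\ge n/L^2$, that the conclusion of Proposition~\ref{prop:spread} holds, that $|E_n|\le dn$, and that $W\le C_2n$. By \eqref{eq:W}, we can choose $C_2$ so that the last condition fails with probability at most $e^{-n}$.

On $\mathcal E$, at least $\delta^2n^2/2$ ordered nonadjacent pairs satisfy $H_v\Hh_u\ge e^{L/2}$, and $\mathcal N_t/n\le C_2/L$. By Lemma~\ref{lem:edge} and Proposition~\ref{prop:spread},
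\[
\partial_{d'}U_n\ge cL\,\Pp(\mathcal E)-C,\qquad
-\partial_LU_n=\frac{\E\mathcal N_t}n\le\frac{C_2}L\,\Pp(\mathcal E)+C(L^{-2}+n^{-3}).
\]
Fix a large $L_0$, and follow the curve
\[
d'(L)=d-\int_L^{n^2}x^{-7/4}dx,\qquad L_0\le L\le n^2 .
\]
Since $cL^{-3/4}\ge C_2/L$, the derivative of $U_n$ along this curve is at least $-C(L^{-7/4}+n^{-3})$. Hence
\begin{equation}\label{eq:curve}
U_n(d,n^2)\ge U_n(d'(L_0),L_0)-CL_0^{-3/4}-C/n .
\end{equation}

Consider first the final point of the curve. The least singular value of $Y_n$ is at least $e^{-W}$, so
\[
0\le\Psi_t-\Psi_0\le\tfrac n2\log(1+t^2e^{2W})\le Cn(te^W)^{1/2}.
\]
By \eqref{eq:W}, $U_n(d,n^2)-n^{-1}\E\Psi_0\to0$.

Consider next the initial point, where $t=t_0:=e^{-L_0}$. We insert the upper bound of Lemma~\ref{lem:edge} into \eqref{eq:russo}. The off-diagonal blocks make a vanishing contribution, since $\sum_v\|\mathcal G_{uv}\|^2\le2t_0^{-2}$. The diagonal blocks converge in law to the root block of the tree. By \eqref{eq:bounds} and Proposition~\ref{prop:tight},
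\[
\limsup_{n\to\infty}\partial_{d'}U_n(d',L_0)\le CL_0^{2/3}.
\]
These derivatives are also bounded above by $CL_0$, uniformly in $n$ and $d'$. Integrating over an interval of length at most $\frac43L_0^{-3/4}$, we obtain
\[
\liminf_{n\to\infty}U_n(d'(L_0),L_0)\ge\Phi_{t_0}(z)-CL_0^{-1/12}\ge\Phi(z)-CL_0^{-1/12}.
\]
Combining this with \eqref{eq:curve} and letting $L_0\to\infty$ gives $\liminf_nn^{-1}\E\Psi_0\ge\Phi(z)$.

Finally, $\Psi_0\le\Psi_t$ and $\Psi_t/n\to\Phi_t(z)$ in $L^1$ for every fixed $t$. Therefore
\[
\limsup_{n\to\infty}\E|\Psi_0/n-\Phi(z)|\le2\big(\Phi_t(z)-\Phi(z)\big),
\]
which tends to zero with $t$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:esd}]
Lemma~\ref{lem:anti} and the bound on $\Psi_1$ give
\[
n^{-1}\E\big|\log|\det(z-A_n)|\big|\le C\big(1+|z|^2+|\log\im z|\big),
\]
with $C$ independent of $z\in\C_+$. By Proposition~\ref{prop:logdet} and dominated convergence, for every $f\in C_c^\infty(\C_+)$,
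\[
\int f\,d\mu_{A_n}=\frac1{2\pi n}\int\Delta f(z)\log|\det(z-A_n)|\,d^2z
\longrightarrow\frac1{2\pi}\int\Delta f\,\Phi\,d^2z=\int f\,d\mu
\]
in $L^1$. Uniform approximation extends this to $f\in C_c(\C_+)$.

If $V$ is real, the entrywise conjugate $\overline{A_n}$ satisfies the same hypotheses, and $\Phi(\overline z)=\Phi(z)$. So Proposition~\ref{prop:logdet} also holds in the lower half-plane. The dominating function is locally integrable across the real axis, so the convergence holds for all $f\in C_c^\infty(\C)$. Since $\mu$ is a probability measure, $\mu_{A_n}\to\mu$ weakly in probability.
\end{proof}

\end{document}
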